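\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bU}{\mathbf U}
\newcommand{\bD}{\boldsymbol\Delta}
\newcommand{\sA}{\mathsf A}
\newcommand{\sI}{\mathsf I}
\newcommand{\sS}{\mathsf S}

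\title[High-degree vanishing with algebraic coefficients]
{The optimal high-degree vanishing range for $\SL_n(\Z)$ with algebraic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V_\lambda$ be an irreducible algebraic representation of $\GL_n$ whose
highest weight has $s+1$ distinct entries. We prove that
\[
 H^{\binom n2-i}(\SL_n(\Z);V_\lambda)=0
 \quad\text{if}\quad i<n-1-\sum_t\min(\lambda_t-\lambda_{t+1},4)
 \quad\text{or}\quad 2i<n-1-3s .
\]
The case $\lambda=0$ is the Church--Farb--Putman conjecture, recently proved by
Deng. The resulting range in terms of $n$ and $s$ is optimal for all
$1\le s\le n-1$. We filter the automorphic forms with a given cuspidal support
by modules induced from segments. Apart from the trivial support, this requires
control of central zeros of Rankin--Selberg $L$-functions and of one
cancellation for Speh representations. A weighted count, carried out one
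segment at a time, gives the degree bound. Elliptic and Siegel cusp forms
supply classes that attain it.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Put $\Gamma_n=\SL_n(\Z)$ and $N_n=\binom n2$, and let $\St_n$ be the rational
Steinberg module. For every $\Q\Gamma_n$-module $V$, the duality theorem of
Borel and Serre \cite{BS} identifies $H^{N_n-i}(\Gamma_n;V)$ with
$H_i(\Gamma_n;\St_n\otimes V)$. We call $i$ the \emph{codimension}.
Deng \cite[Theorem~1.1]{Deng} has proved the conjecture of Church, Farb and
Putman \cite{CFP14} that these groups are zero for $V=\Q$ and $i<n-1$.
His estimates depend on the absence of gaps in the Harish--Chandra parameter
of the trivial representation, and they do not cover other algebraic
coefficients \cite[Section~1.6]{Deng}. We treat all of them.

Let $V_\lambda$ be the irreducible algebraic representation of $\GL_n(\C)$ of
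highest weight $\lambda_1\ge\dots\ge\lambda_n$, and set
\[
 a_t=\lambda_t-\lambda_{t+1}\quad(1\le t<n),\qquad
 s(\lambda)=\#\{t:a_t\ne0\}.
\]

\subsection{Main results and previous work}

\begin{theorem}\label{thm:main}
For every $n\ge2$ and every $\lambda$, we have
$H^{N_n-i}(\Gamma_n;V_\lambda)=0$ whenever
\[
 i<n-1-\sum_{t=1}^{n-1}\min(a_t,4)\qquad\text{or}\qquad 2i<n-1-3s(\lambda).
\]
\end{theorem}

Thus all weights with $s(\lambda)=s$, however large, have no cohomology in
codimension less than
\[
 \mu(n,s)=\max\Bigl\{0,\ \Bigl\lceil\frac{n-1-3s}2\Bigr\rceil,\ n-1-4s\Bigr\}.
\]
This bound is exact.

\begin{theorem}\label{thm:sharp}
\textup{(i)} For all $1\le s\le n-1$ there is a weight $\lambda$ with
$s(\lambda)=s$ and $H^{N_n-\mu(n,s)}(\Gamma_n;V_\lambda)\ne0$.

\textup{(ii)} Suppose that every nonzero $a_t$ is even and at least $24$, and
that every entry of $\lambda$ occurs at least $12$ times. Then the highest
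degree in which $H^*(\Gamma_n;V_\lambda)$ is nonzero is
$N_n-n+1+4s(\lambda)$.
\end{theorem}

For $\lambda=0$, Theorem~\ref{thm:main} is Deng's theorem. For general
$\lambda$ and $n$, the earlier results known to us concern $i\le2$ and involve
$\|\lambda\|=\sum_t ta_t$. Church--Farb--Putman \cite{CFP19} treat $i=0$,
extending the theorem of Lee--Szczarba \cite{LS}. Church--Putman
\cite[Theorem~A]{CP} prove vanishing for $i=1$ and $n\ge3+\|\lambda\|$.
Br\"uck--Miller--Patzt--Sroka--Wilson \cite[Remark~8.10]{BMPSW} record an
analogue for $i=2$. Since
\[
 \sum_t\min(a_t,4)\le\min\bigl(\|\lambda\|,\sqrt{8\|\lambda\|}\bigr),
\]
Theorem~\ref{thm:main} contains the range $n\ge i+2+\|\lambda\|$ for every
$i$, and it reduces the dependence on $\|\lambda\|$ to a square root.

\subsection{The automorphic framework and the degree bound}
Like Deng, we begin with Franke's comparison theorem and filtration
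\cite{Fr98}. The infinitesimal character is the set
$\Omega_\lambda=\{t-\lambda_t:1\le t\le n\}$, whose gaps have the nonzero
$a_t$ as their lengths. A cuspidal support partitions this set. Two of its
factors are \emph{linked} if they differ by $|\det|$. There are three steps.
\begin{enumerate}
\item \emph{Reduce to segments.} Each link defines a submodule by the vanishing
of constant terms. We filter by the links at which a central $L$-value
vanishes. Every graded piece is induced from modules supported on single
chains of links (Proposition~\ref{prop:structure}).
\item \emph{Estimate each segment.} For characters we use Franke's calculation
for the trivial support \cite{Fr08}. For factors of rank two, the highest class
of a Speh representation cancels (Theorem~\ref{thm:rank-two}). The constant
$4$ depends on this cancellation.
\item \emph{Distribute the gaps.} A gap of length $a$ receives the allowance
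$\min(a,4)$, which is shared among the segments that straddle it. We prove a
strict inequality for each segment and conclude by integrality.
\end{enumerate}

Several ideas are taken from \cite{Deng}: separation by constant terms, cuts
in an interval of characters, and the comparison of a weighted depth with the
bounds of Chenevier--Lannes. Deng analyses central zeros for one cuspidal
factor and for two factors of rank two. Step~(1) does so for every support.
We use his degree count for the trivial support, but not his estimates for
the other supports.

\subsection{Organization of the paper}
Section~\ref{sec:setup} collects the known results that we need, and
Section~\ref{sec:constant} carries out the reduction to segments.
Section~\ref{sec:bound} deduces Theorem~\ref{thm:main} from this reduction and
Theorem~\ref{thm:rank-two}, which is proved in Section~\ref{sec:residue}.
Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp} and ends with the example
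of symmetric powers.

\subsection{Scope}
We work at full level and in characteristic zero. We do not determine the
highest nonzero degree for every individual weight, and we do not claim that
the term $\min(a_t,4)$ is optimal when $a_t$ is small.
Theorem~\ref{thm:sharp}(i) uses the transfer of one Siegel eigenform to
$\GL_4$, for which our references rely on Arthur's classification. The other
results do not use it.

\section{Cohomological and automorphic setup}\label{sec:setup}

\subsection{Complementary degrees and induction}
For a set of integers $\Omega=\{x_1<\dots<x_n\}$ and $\varepsilon\in\Z/2$,
define a representation of $\GL_n(\R)$ by
\[
 F_{\Omega,\varepsilon}=V_{(1-x_1,\dots,n-x_n)}\otimes|\det|^{-(n+1)/2}
 \operatorname{sgn}(\det)^\varepsilon .
\]
Its dual has Harish--Chandra parameter $\Omega$. A
$(\mathfrak{gl}_n,\mathrm O_n)$-module $M$ \emph{has parameter} $\Omega$ if it
has this generalized infinitesimal character. We then write
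\[
 \cH^j_\varepsilon(M)=H^{N_n+n-j}(\mathfrak{gl}_n,\mathrm O_n;M\otimes F_{\Omega,\varepsilon}),
 \qquad j(M)=\inf\{j:\cH^j_0(M)\oplus\cH^j_1(M)\ne0\}.
\]
An exact sequence $0\to M'\to M\to M''\to0$ gives exact sequences
\begin{equation}\label{eq:les}
 \cH^{j+1}_\varepsilon(M'')\to\cH^j_\varepsilon(M')\to\cH^j_\varepsilon(M)
 \to\cH^j_\varepsilon(M'')\to\cH^{j-1}_\varepsilon(M').
\end{equation}
If the centre of $\mathfrak{gl}_n$ acts on $M$ by scalars, put
$\widetilde M=M\otimes\C[\log|\det|]$. The centre has cohomology in degrees
$0$ and $1$ on $\C$, but only in degree $0$ on $\C[\log|\det|]$. So the
cohomology of $\widetilde M$ is the $(\mathfrak{sl}_n,\mathrm O_n)$-cohomology
of $M$, and $j(\widetilde M)=j(M)+1$. The symbol $\times$ denotes normalized
parabolic induction.

\begin{lemma}\label{lem:induction}
Let $M_1,\dots,M_r$ have pairwise disjoint parameters $\Omega_a$ of sizes
$n_a$. Put $o_a=n_1+\dots+n_{a-1}$ and
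$\kappa=\sum_{a<b}\#\{(x,y)\in\Omega_a\times\Omega_b:x<y\}$. Then
\[
 \cH^j_\varepsilon(M_1\times\dots\times M_r)\cong
 \bigoplus_{j_1+\dots+j_r+\kappa=j}\ \bigotimes_a\cH^{j_a}_{\varepsilon+o_a}(M_a).
\]
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of the $\Omega_a$, and let $\mathfrak n$ be the
nilradical of the parabolic. Apply Shapiro's lemma, the Hochschild--Serre
spectral sequence and Kostant's theorem \cite[III.2--3]{BW}. The constituents of
$H^*(\mathfrak n;F_{\Omega,\varepsilon})$ correspond to the ordered partitions
of $\Omega$ into sets of sizes $n_a$. By Wigner's lemma, only
$(\Omega_1,\dots,\Omega_r)$ contributes. It lies in degree
$\dim\mathfrak n-\kappa$. If $\Omega_a=\{y_1<y_2<\cdots\}$, its algebraic part
has highest weight $(o_a+t-y_t)_t$ on the $a$-th factor. The square root of the
modulus character is $|\det|^{(n-n_a-2o_a)/2}$ there, so the resulting
coefficient is $F_{\Omega_a,\varepsilon+o_a}$. The K\"unneth formula finishes
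the proof.
\end{proof}

\subsection{Cuspidal supports and the comparison theorem}
All automorphic forms are $\GL_n(\widehat\Z)$-invariant and
$\mathrm O_n$-finite. They are finite under the centre of
$U(\mathfrak{gl}_n)$, but no central character is imposed. We identify an
automorphic representation with its space of such vectors.

A \emph{support} with parameter $\Omega$ is a finite set $\fc$ of cuspidal
representations $\tau=\pi|\det|^{c}$ whose Harish--Chandra parameters $B_\tau$
partition $\Omega$. Here $\pi$ is a level-one cuspidal representation of some
$\PGL_k$. We call $k$ the \emph{rank}, $c$ the \emph{centre}, and the elements of
$B_\tau$ the \emph{weights} of $\tau$. The elements of rank one are the
characters $|\cdot|^x$ with $x\in\Z$. Let $\cA_\fc$ be the module of automorphic
forms with cuspidal support $\fc$. By \cite[Theorem~18]{Fr98} and \cite{FS},
\begin{equation}\label{eq:franke}
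 H^{N_n-i}(\GL_n(\Z);F_{\Omega,\varepsilon})\cong
 \bigoplus_{\fc}\cH^{n+i}_\varepsilon(\cA_\fc),
\end{equation}
where $\fc$ runs over the supports with parameter $\Omega$. For
$\Omega=\Omega_\lambda$, the sum of the left side over $\varepsilon$ is
$H^{N_n-i}(\Gamma_n;V_\lambda)$.

By Clozel's purity lemma \cite[Lemme~4.9]{Clozel}, $B_\tau$ is symmetric about
$c$, and $\tau_\infty$ is induced from factors $\sigma(x,y)$ indexed by the pairs
$x\le y$ in $B_\tau$ with $x+y=2c$. For $x<y$, this is the essentially discrete
series of $\GL_2(\R)$ with parameter $\{x,y\}$. For $x=y$, it is a character of
$\GL_1(\R)$ with parameter $x$. Put $w=\max B_\tau-\min B_\tau$, and let
$\Lambda$ denote completed $L$-functions.

\begin{lemma}\label{lem:weights}
We have $w\ge11,\,22,\,19,\,23$ for $k=2$, $k=3$, $k=4$, $k\ge5$, respectively.
If $k=2$, then $w$ is odd, and $\Lambda(\frac12,\pi)=0$ implies $w\ge17$.
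\end{lemma}

\begin{proof}
The first assertion follows from the classification for $w\le22$ in
\cite[Theorem~F]{CL}. For $k=2$, the representation comes from an eigenform of
weight $w+1$. If $w<17$, this is the discriminant or its product with the
Eisenstein series of weight four. Both are positive on the imaginary axis, so
their Mellin transforms have no real zero.
\end{proof}

\subsection{Segments and Speh representations}
A \emph{link} of $\fc$ is a subset $\{\tau,\tau|\det|\}$. Its \emph{lower end} is
$\tau$, its \emph{upper end} is $\tau|\det|$, and its \emph{midpoint} is the mean
of the two centres. A \emph{segment of type} $(k,\ell)$ is a subset
$U=\{\tau,\tau|\det|,\dots,\tau|\det|^{\ell-1}\}$ with $\tau$ of rank $k$. The
\emph{span} of $U$ is the closed real interval between its extreme centres, and
$c(U)$ is the midpoint of the span. The set $B_U$ of weights of $U$ is a
disjoint union of $k$ integer intervals $L_1<\dots<L_k$ of length $\ell$, its
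\emph{bands}. Each element of $U$ has one weight in each band.

Let $J_U\subset\cA_U$ be the twisted Speh representation with support $U$
\cite{MW89}. It is the Langlands quotient of the product of the elements of $U$
in decreasing order. Its only nonzero cuspidal constant term belongs to the
increasing order. Up to twist, these representations exhaust the discrete
spectrum with regular integral parameter. Put
\[
 b(k,\ell)=\ell\lfloor k^2/4\rfloor+\binom\ell2\binom k2 .
\]
If $U$ is divided into an upper part of length $\ell_1$ followed by a lower part
of length $\ell_2$, the integer $\kappa$ of Lemma~\ref{lem:induction} is
\begin{equation}\label{eq:additive}
 \kappa=\binom k2\ell_1\ell_2=b(k,\ell)-b(k,\ell_1)-b(k,\ell_2).
\end{equation}

\begin{proposition}\label{prop:known}
Let $U$ be a segment of type $(k,\ell)$, and put $b=b(k,\ell)$.
\begin{enumerate}
\item[(i)] We have $j(\widetilde J_U)\ge b+1$. If $k$ is even, then
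$\cH^{b+1}_\varepsilon(\widetilde J_U)\ne0$ for both $\varepsilon$.
\item[(ii)] If $k=2$, then
$\cH^{b+1+t}_\varepsilon(\widetilde J_U)\cong H^t(\mathrm{SU}(\ell);\C)$ for both
$\varepsilon$.
\item[(iii)] If $k=1$, then $j(\cA_U)\ge2\ell-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The real component of $J_U$ is cohomologically induced from
$\GL_\ell(\C)^{\lfloor k/2\rfloor}$, with an extra factor $\GL_\ell(\R)$ when $k$
is odd, and $\dim(\mathfrak u\cap\mathfrak p)=b$. For even $k$, its restriction
to the identity component has two constituents, which $\mathrm O_{k\ell}$
interchanges. Now (i) and (ii) are the formulas of \cite{Speh} and
\cite[Theorem~5.5]{VZ}; compare \cite[Proposition~3.10]{Deng}.
Part (iii) says that the summand of $H^q(\Gamma_\ell;\C)$ with the support of the
trivial representation is zero for $q>N_\ell-\ell+1$. This follows from
\cite[Theorems~7.10--7.11]{Fr08}, as shown in \cite[Theorem~2.10]{Deng}.
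\end{proof}

\begin{lemma}\label{lem:nested}
Let $U,U'$ be disjoint segments of a support, and suppose that their spans meet.
Then exactly half of the pairs $(x,x')\in B_U\times B_{U'}$ satisfy $x<x'$.
If $\sigma(x,y)$ and $\sigma(x',y')$ are real factors of elements of $U$ and $U'$,
then $x<x'\le y'<y$ or $x'<x\le y<y'$. In particular, the underlying
representations $\pi$ and $\pi'$ are not isomorphic.
\end{lemma}

\begin{proof}
The bands $L_t$ and $L'_u$ are disjoint intervals, so they are totally ordered.
Every centre of $U$ is the mean of a point of $L_t$ and a point of $L_{k+1-t}$.
If $L_t<L'_u$ and $L_{k+1-t}<L'_{k'+1-u}$, the span of $U$ would lie strictly
below that of $U'$. The two opposite inequalities cannot both hold either. Thus
$L_t<L'_u$ if and only if $L_{k+1-t}>L'_{k'+1-u}$. This gives the first two
assertions, and the second gives $w\ne w'$.
\end{proof}

\section{Constant terms and induction from segments}\label{sec:constant}

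\subsection{The submodule attached to a link}
Fix a support $\fc$, and let $\cL$ be its set of links. For an ordered partition
$\bU=(U_1,\dots,U_r)$ of $\fc$, let
\[
 \CT_\bU:\cA_\fc\longrightarrow\cA_{U_1}\times\dots\times\cA_{U_r}
\]
be the normalized constant term followed by projection to the indicated
supports on the Levi factors. The sets $B_\tau$ are disjoint, so this is also the
projection to a generalized infinitesimal character. These module maps are
transitive under refinement of $\bU$. A form is determined by its cuspidal
constant terms \cite[I.3.4]{MW95}, that is, by its images for all total orders
of $\fc$.

For $e\in\cL$, let $\cF_e\subset\cA_\fc$ be the common kernel of the constant
terms for the total orders in which the upper end of $e$ precedes the lower end.
Transitivity gives two properties.
\begin{enumerate}
\item[(a)] If the upper end of $e$ lies in an earlier part of $\bU$ than the
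lower end, then $\CT_\bU\cF_e=0$.
\item[(b)] If $e\subset U_a$, then $\CT_\bU$ maps $\cF_e$ into the submodule
obtained by replacing $\cA_{U_a}$ by its own submodule $\cF_e$.
\end{enumerate}

Let $S\subset\cL$. The components of the graph $(\fc,S)$ are segments. For an
ordering $\bD=(\Delta_1,\dots,\Delta_r)$ of them, put
\[
 \cI_{\bD}=\widetilde J_{\Delta_1}\times\dots\times\widetilde J_{\Delta_r}
 \subset\cA_{\Delta_1}\times\dots\times\cA_{\Delta_r}.
\]
Its elements are the finite sums $\sum_\alpha\partial_z^\alpha f_{\alpha,z}|_{z=0}$,
where the $f_{\alpha,z}$ are uniquely determined flat sections of
$J_{\Delta_1}|\det|^{z_1}\times\dots\times J_{\Delta_r}|\det|^{z_r}$.
Choose an ordering $\bD(S)$ in which $c(\Delta_a)$ is weakly decreasing, and write
$\cI_S=\cI_{\bD(S)}$. Let $E(f,z)$ be the Eisenstein series of a flat section.
Franke's main value defines a linear map
\[
 E_S:\cI_S\longrightarrow\cA_\fc .
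\]
It sends $\partial^\alpha_zf_z|_{z=0}$ to the constant Laurent coefficient of
$\partial^\alpha_zE(f,z)$ along a fixed generic line through $0$ in the
hyperplane $\sum_a|B_{\Delta_a}|z_a=0$. For $r=1$ it is the inclusion. In general
it is not a module map. Below, holomorphy and invertibility of operators are
understood on each $\mathrm O_n$-type of the compact realization.

\begin{lemma}\label{lem:eisenstein}
\textup{(i)} The images of the maps $E_S$ span $\cA_\fc$.

\textup{(ii)} If $e\in S$, then $E_S(\cI_S)\subset\cF_e$.

\textup{(iii)} The map $\CT_{\bD(S)}\circ E_S$ is the identity of $\cI_S$. If the
standard intertwining operator $M(z)$ from $\bD(S)$ to another ordering $\bD'$ is
holomorphic and invertible at $0$, then $\CT_{\bD'}\circ E_S$ is a bijection onto
$\cI_{\bD'}$.
\end{lemma}

\begin{proof}
By \cite[Theorem~14]{Fr98}, the graded pieces of a finite filtration of $\cA_\fc$
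are spanned by the main values of derivatives of Eisenstein series induced from
discrete data in the closed positive chamber. Associate data in this chamber
have the same image in the graded piece. By \cite{MW89}, the associate classes
with support $\fc$ correspond to the subsets $S$. Derivatives along the diagonal
of $\C^r$ supply the powers of $\log|\det|$. This proves (i).

A constant term of $E(f,z)$ is a finite sum of meromorphic families indexed by
minimal double coset representatives \cite[Section~6.10]{BL}. Each nonzero family
distributes the elements of $\fc$ among the Levi factors. It has an infinitesimal
character on the Levi which is holomorphic in $z$. Hence the main values of its
derivatives have the generalized infinitesimal character of that distribution,
and $\CT_\bU\circ E_S$ is computed from the family with distribution $\bU$.
A minimal representative preserves the order within each $\Delta_a$, and only the
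increasing order occurs for $J_{\Delta_a}$. This proves (ii).

For $\bU=\bD'$ the family is $M(z)f_z$. The composite in (iii) is therefore
$\partial^\alpha_zf_z|_0\mapsto\partial^\alpha_z(M(z)f_z)|_0$, and the same formula
with $M(z)^{-1}$ defines its inverse.
\end{proof}

\begin{proposition}\label{prop:direct}
As vector spaces, $\cA_\fc=\bigoplus_SE_S(\cI_S)$ and
$\cF_e=\bigoplus_{S\ni e}E_S(\cI_S)$.
\end{proposition}

\begin{proof}
If $e\notin S$, the component containing the upper end of $e$ precedes the one
containing the lower end in $\bD(S)$. Hence $\CT_{\bD(S)}\cF_e=0$ by (a), and
$\CT_{\bD(S)}\circ E_{S'}=0$ unless $S'\subset S$. Let $\phi=\sum_SE_S(x_S)$, and
let $S$ be minimal with $x_S\ne0$. Then $\CT_{\bD(S)}\phi=x_S\ne0$, so the sum is
direct. If $\phi\in\cF_e$, subtract the terms with $e\in S$. A minimal remaining
$S$ would contradict $\CT_{\bD(S)}\cF_e=0$.
\end{proof}

Put $\cF_G=\bigcap_{e\in G}\cF_e$, with $\cF_\varnothing=\cA_\fc$. For disjoint
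subsets $G,C\subset\cL$, of \emph{glued} and \emph{cut} links, define the module
\[
 \cA_\fc[G,C]=\cF_G\Big/\sum_{e\in C}\cF_{G\cup\{e\}} .
\]
As a vector space, it is the sum of the $\cI_S$ with
$G\subset S\subset\cL\setminus C$. For $e\notin G\cup C$ we therefore have an exact
sequence of modules
\begin{equation}\label{eq:cut}
 0\to\cA_\fc[G\cup\{e\},C]\to\cA_\fc[G,C]\to\cA_\fc[G,C\cup\{e\}]\to0 .
\end{equation}
Moreover, $\CT_{\bD(S)}$ induces an isomorphism of modules
\begin{equation}\label{eq:vertex}
 \cA_\fc[S,\cL\setminus S]\cong\cI_S .
\end{equation}
For $U\subset\fc$, the notation $\cA_U[G,C]$ refers to the links of $G$ and $C$
contained in $U$.

\begin{lemma}\label{lem:compare}
Let $\bU$ be an ordered partition of $\fc$. Suppose that every link between
different parts belongs to $C$ and has its upper end in the earlier part.
For $G\subset S\subset\cL\setminus C$, let $\bD'(S)$ list the components of
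$(\fc,S)$ part by part, with weakly decreasing centres within each part. Suppose
that each intertwining operator from $\bD(S)$ to $\bD'(S)$ is holomorphic and
invertible at $0$. Then $\CT_\bU$ induces an isomorphism
\[
 \cA_\fc[G,C]\cong\cA_{U_1}[G,C]\times\dots\times\cA_{U_r}[G,C].
\]
\end{lemma}

\begin{proof}
The map exists by (a) and (b). It is compatible with \eqref{eq:cut}, and induction
is exact. By the five lemma we may assume that $G=S$ and $C=\cL\setminus S$.
Under \eqref{eq:vertex}, the map is then $\CT_{\bD'(S)}\circ E_S$, which is
bijective by Lemma~\ref{lem:eisenstein}(iii).
\end{proof}

\subsection{Intertwining operators and central zeros}

\begin{lemma}\label{lem:exchange}
Let $U,U',\pi,\pi'$ be as in Lemma~\ref{lem:nested}. Let $\Delta\subset U$ be a
segment with span $[a,b]$, and let $\Delta'\subset U'$ be a segment with set of
centres $Y$. Near the origin, the standard operator
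\[
 J_\Delta|\det|^z\times J_{\Delta'}|\det|^{z'}\longrightarrow
 J_{\Delta'}|\det|^{z'}\times J_\Delta|\det|^z
\]
is $(z-z')^v$ times a holomorphic family of isomorphisms, where
\[
 v=\bigl(\mathbf 1_Y(a-\tfrac12)-\mathbf 1_Y(b+\tfrac12)\bigr)
 \operatorname{ord}_{u=1/2}\Lambda(u,\pi\times\pi'^\vee).
\]
\end{lemma}

\begin{proof}
Embed $J_\Delta$ and $J_{\Delta'}$ in cuspidally induced representations by their
constant terms. Our operator is the restriction of the composite of the operators
that exchange one element of $\Delta$ with one element of $\Delta'$. At level one,
each of these is a ratio of completed $L$-functions times a nonzero constant
times the normalized real operator \cite[I.1, II.1]{MW89}.

The real operator is a composite of exchanges of factors $\sigma(x,y)$ and
$\sigma(x',y')$. By Lemma~\ref{lem:nested}, the intervals $[x,y]$ and $[x',y']$ are
strictly nested. By Speh's criterion, the product of two such factors is
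irreducible; see \cite[Theorem~2 and Remark~5]{Prasad}. In the order of weakly
decreasing exponents, the normalized exchange is holomorphic and nonzero
\cite[I.1]{MW89}, hence bijective. The exchange in the opposite order is its
inverse. So the composite of the normalized operators is holomorphic and
invertible. Its restriction to the product of the Speh representations is
injective, hence bijective, because source and target have the same finite
multiplicities of compact types.

The ratios of $L$-functions telescope to
\[
 \prod_{y\in Y}\frac{\Lambda(a-y+z-z',\pi\times\pi'^\vee)}
                    {\Lambda(b+1-y+z-z',\pi\times\pi'^\vee)} .
\]
As $\pi\not\cong\pi'$ and both have trivial central character, the $L$-function is
entire and has no zero outside the open critical strip \cite[II.2]{MW89}. At
$z=z'$ all the arguments lie in $\frac12\Z$, so only the argument $\frac12$
contributes to the order of the product.
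\end{proof}

Call a link between twists of $\pi$ \emph{special} if its midpoint is the centre
of an element $\pi'|\det|^{c'}$ of $\fc$ with
$\Lambda(\frac12,\pi\times\pi'^\vee)=0$. By the functional equation, this
vanishing condition is symmetric in $\pi$ and $\pi'$.

\begin{proposition}\label{prop:structure}
Suppose that $G\cup C$ contains all special links. Let $U_1,\dots,U_r$ be the
components of $(\fc,\cL\setminus C)$, numbered so that $c(U_a)$ is weakly
decreasing. Then
\[
 \cA_\fc[G,C]\cong\cA_{U_1}[G,\varnothing]\times\dots\times\cA_{U_r}[G,\varnothing].
\]
\end{proposition}

\begin{proof}
The first hypothesis of Lemma~\ref{lem:compare} is clear. For the second, factor
the operator from $\bD(S)$ to $\bD'(S)$ into exchanges of the pairs whose order is
reversed. Such a pair $\Delta\subset U$, $\Delta'\subset U'$ lies in distinct
components and satisfies
\begin{equation}\label{eq:reversed}
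 c(\Delta)\ge c(\Delta'),\qquad c(U)\le c(U').
\end{equation}
So the spans of $U$ and $U'$ meet, and it suffices to show that $v=0$ in
Lemma~\ref{lem:exchange}. Let $[a,b]$ and $[a',b']$ be the spans of $\Delta$ and
$\Delta'$.

If $v<0$, then $b+\frac12\in Y$ and $a-\frac12\notin Y$. Hence $a'>a$ and $b'>b$,
contrary to \eqref{eq:reversed}.

If $v>0$, the central value vanishes and $a'<a\le b'+\frac12\le b$. Here
$a-\frac12$ is a centre in $\Delta'$, and $b'+\frac12$ is a centre in $\Delta$.
A link of $\fc$ immediately below $\Delta$ is therefore special. It is not in $S$,
hence not in $G$, so it lies in $C$. Thus $a$ is the least centre in $U$. In the
same way, $b'$ is the greatest centre in $U'$. It follows that
$2c(U)\ge a+b>a'+b'\ge2c(U')$, again contrary to \eqref{eq:reversed}.
\end{proof}

\subsection{Degrees for one segment}
A support consisting of one segment has no special links, so
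Proposition~\ref{prop:structure} applies to it for all $G$ and $C$. The induction
in part (ii) below is that of \cite[Proposition~7.5]{Deng}.

\begin{proposition}\label{prop:segment}
Let $G$ be a set of links in a segment $U$ of type $(k,\ell)$.
\begin{enumerate}
\item[(i)] We have $j(\cA_U[G,\varnothing])\ge b(k,\ell)+1$.
\item[(ii)] If $k=1$, then $j(\cA_U[G,\varnothing])\ge2\ell-1-2|G|$.
\end{enumerate}
\end{proposition}

\begin{proof}
The module is filtered by modules $\cI_S$. Each of these satisfies the bound in
(i), by Lemma~\ref{lem:induction}, Proposition~\ref{prop:known}(i) and
\eqref{eq:additive}.

For (ii), the case $G=\varnothing$ is Proposition~\ref{prop:known}(iii). Otherwise
write $G=G'\sqcup\{e\}$. By Proposition~\ref{prop:structure}, $\cA_U[G',\{e\}]$ is
induced from two segments. Induction on $|G|$ gives
\[
 j(\cA_U[G',\varnothing])\ge2\ell-1-2|G'|,\qquad
 j(\cA_U[G',\{e\}])\ge2\ell-2-2|G'|.
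\]
Now apply \eqref{eq:les} to \eqref{eq:cut}.
\end{proof}

\section{The degree bound and proof of the main theorem}\label{sec:bound}

We use one result from a later section. Theorem~\ref{thm:rank-two} improves
Proposition~\ref{prop:segment}(i) by $2$ when $k=2$, $\ell\le5$, and some link of
$U$ is not in $G$.

\subsection{The contribution of a block}
Fix a support $\fc$ with parameter $\Omega=\Omega_\lambda$. By \eqref{eq:cut},
$\cA_\fc$ is filtered by the modules $\cA_\fc[G,C]$ for which $G\sqcup C$ is the
set of special links. Fix such a pair, and write $j=j(\cA_\fc[G,C])$.

A \emph{block} is a component $P$ of $(\fc,\cL\setminus C)$ of type $(k,\ell)$ with
$k\ge2$. It is \emph{rigid} if $k=2$, $2\le\ell\le5$, and all its links are special.
Put $\delta_P=2k\ell-b(k,\ell)-3$ if $k=2$, $2\le\ell\le5$ and $P$ is not rigid.
Put $\delta_P=2k\ell-b(k,\ell)-1$ otherwise. In both cases
$j(\cA_P[G,\varnothing])\ge2k\ell-\delta_P$. The nonnegative values of
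$2k\ell-b(k,\ell)-1$ are the following.
\begin{equation}\label{eq:table}
\begin{array}{c|cccccc|ccc|cc|c|c|c}
 k&2&2&2&2&2&2&3&3&3&4&4&5&6&7\\
 \ell&1&2&3&4&5&6&1&2&3&1&2&1&1&1\\\hline
 2k\ell-b(k,\ell)-1&2&4&5&5&4&2&3&4&2&3&1&3&2&1
\end{array}
\end{equation}

A \emph{hole} is an integer between $\min\Omega$ and $\max\Omega$ which is not in
$\Omega$. A \emph{gap} is a maximal interval of holes. A \emph{character interval}
is a maximal interval of weights of characters in $\fc$. For an integer
$x\notin B_P$, put
\[
 d_P(x)=\min\bigl(\#\{y\in B_P:y<x\},\ \#\{y\in B_P:y>x\}\bigr).
\]
We say that $x$ lies \emph{under} $P$ if $d_P(x)>0$. In that case
$\ell\le d_P(x)\le\ell\lfloor k/2\rfloor$. The functions $d_P$ and $D=\sum_Pd_P$
are constant on each gap and on each character interval.

Let $I$ be a character interval, and let $\pi$ underlie $P$. If
$\Lambda(\frac12,\pi)=0$, let $\nu_P(I)$ count the links of $I$ whose midpoint is
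a centre in $P$. Otherwise put $\nu_P(I)=0$. Then
\begin{equation}\label{eq:nu}
 \nu_P(I)\le|I|-1,\qquad\sum_I\nu_P(I)\le\ell,\qquad
 \nu_P(I)>0\ \Longrightarrow\ k\text{ is even and }d_P(I)=k\ell/2 .
\end{equation}
The last statement holds because an element of $P$ is then symmetric about a
half-integer in the real interval spanned by $I$.

For distinct blocks, let $p(P,P')$ be the smaller of the numbers of pairs in
$B_P\times B_{P'}$ with $x<x'$ and with $x>x'$. Define
\[
 Q_P=\frac12\sum_{P'\ne P}p(P,P'),\qquad
 y_P(I)=d_P(I)\Bigl(|I|-\frac1{D(I)}\Bigr)-2\nu_P(I),\qquad Y_P=\sum_Iy_P(I).
\]
In sums attached to $P$, the letters $I$ and $g$ run over the character intervals
and the gaps under $P$. Let $u$ be the number of character intervals with $D(I)=0$.

\begin{lemma}\label{lem:degree}
We have $j-2n\ge\sum_P(Q_P+Y_P-\delta_P)-u$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:induction} to Proposition~\ref{prop:structure}. The integer
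$\kappa$ is at least $\sum_PQ_P+\sum_I|I|D(I)$. A character interval $I$ has at
most $\sum_P\nu_P(I)$ special links. In Proposition~\ref{prop:segment}(ii), each
glued link costs $2$ and each cut link costs $1$. So the components within $I$
contribute at least $2|I|-1-2\sum_P\nu_P(I)$. Finally,
$\sum_Py_P(I)=|I|D(I)-1-2\sum_P\nu_P(I)$ when $D(I)>0$.
\end{proof}

Both numbers in the definition of $p(P,P')$ are at least
$\sum_{x\in B_{P'}}d_P(x)$. Counting the pairs separated by a gap $g$ shows that
both are also at least $d_P(g)d_{P'}(g)$. Hence
\begin{equation}\label{eq:Q}
 Q_P\ge\frac12\sum_{P'\ne P}\sum_{x\in B_{P'}}d_P(x),\qquad
 Q_P\ge\frac12d_P(g)\bigl(D(g)-d_P(g)\bigr).
\end{equation}

\begin{lemma}\label{lem:long}
Let $\ell\ge2$, and let $N$ be the number of points of $\Omega$ under $P$. Then
$Y_P\ge0$ and $Q_P+Y_P\ge\ell N/2-\sum_I\nu_P(I)$. If $P$ is rigid and $g$ is a gap
under $P$, then
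\[
 Q_P+Y_P\ge\tfrac12d_P(g)\bigl(D(g)-d_P(g)\bigr)+\min(\ell-1,2).
\]
\end{lemma}

\begin{proof}
We have $y_P(I)\ge\ell|I|-1-2\nu_P(I)$. By \eqref{eq:nu}, this is at least
$(\ell-2)|I|+1$ and at least $\ell|I|/2-\nu_P(I)$. Together with \eqref{eq:Q},
this gives the first two bounds.

Let $P$ be rigid. The midpoints of its links are $\ell-1$ consecutive integers,
and each is the centre of an element of $\fc$. If all these elements are
characters, they lie in one interval $I$ under $P$, and
$y_P(I)\ge(\ell-2)|I|+1\ge\min(\ell-1,2)$. Otherwise one of them belongs to a block
$P'$ of type $(k',\ell')$. Its centre is an integer, so $k'\ge3$. By
Lemma~\ref{lem:nested}, $p(P,P')=\ell k'\ell'$. This exceeds $d_P(g)d_{P'}(g)$ by at
least $\ell\lceil k'/2\rceil\ge4$, so the second bound in \eqref{eq:Q} improves
by $2$.
\end{proof}

Now let $\ell=1$, and let $c$ be the centre of $P$. Call $P$ \emph{exceptional} if
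$k=2$ and some $\nu_P(I)$ is nonzero. In that case put $\eta_P=1$ and
$B_P^*=B_P\cup\{c\pm\frac12\}$. Otherwise put $\eta_P=0$ and $B_P^*=B_P$. A point $x$
under $P$ is \emph{isolated} if $\{x\}$ is a character interval with $D(x)=1$. It is
\emph{bad} if, in addition, $x+1$ is not a hole.

\begin{lemma}\label{lem:short}
Let $\ell=1$.
\begin{enumerate}
\item[(i)] We have $y_P(I)\ge0$, unless $P$ is exceptional and $I=\{c\pm\frac12\}$,
when $y_P(I)=-1/D(I)$. The sum $Q_P+Y_P+\eta_P$ is at least half the number of
nonisolated points of $\Omega\setminus B_P^*$ under $P$.
\item[(ii)] Two bad points on the same side of $c$ differ by at least $13$. If
$k=2$, this holds for any two bad points.
\item[(iii)] Suppose that $P$ is exceptional or that $3\le k\le7$. On each side of
$c$ there are seven integers under $P$ and outside $B_P^*$, at most one of which is
bad.
\end{enumerate}
\end{lemma}

\begin{proof}
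(i) If $\nu_P(I)=0$, then $y_P(I)\ge|I|-1/D(I)$. This is $0$ for an isolated point
and at least $|I|/2$ otherwise. If $\nu_P(I)=1$ and $k\ge4$, then
$y_P(I)\ge2|I|-3\ge|I|/2$ by \eqref{eq:nu}. If $\nu_P(I)=1$ and $k=2$, then
$y_P(I)=|I|-2-1/D(I)$, so $y_P(I)+1\ge|I\setminus B_P^*|$. The weights of other
blocks are counted by \eqref{eq:Q}.

(ii) Let $x<x'$ be the two points. Both have $d_P=1$, so no weight of $P$ lies
between them. Hence $x+1$ is a weight of another block $P'$. As
$d_{P'}(x)=d_{P'}(x')=0$, all of $B_{P'}$ lies strictly between $x$ and $x'$. Now
use Lemma~\ref{lem:weights}.

(iii) If $P$ is exceptional, then $w\ge17$, and we take the seven integers following
$\min B_P$. Otherwise $w\ge19$, so the nine integers following $\min B_P$ are less
than $c$. At most $\lfloor k/2\rfloor-1\le2$ of them lie in $B_P$. The other side is
treated in the same way, and (ii) applies.
\end{proof}

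\subsection{Distribution of the gaps}
For integers $D\ge d\ge1$, put $\psi_\beta(d,D)=\frac12d(D-d)+\beta d/D$. We have
$\psi_\beta-\beta=(D-d)(d/2-\beta/D)$, which is nonnegative when $dD\ge2\beta$.
Checking the remaining pairs gives the following minima over $D$.
\begin{equation}\label{eq:psi}
\begin{array}{c|cccc}
 &\beta=3/2&\beta=3&\beta=4&\beta=7\\\hline
 d=1&5/4&2&7/3&13/4\\
 d=2&3/2&3&11/3&11/2\\
 d\ge3&3/2&3&4&27/4
\end{array}
\end{equation}

\begin{proposition}\label{prop:first}
Put $\beta_g=\min(|g|,4)$ and $R_P=\sum_g\beta_gd_P(g)/D(g)$. Every block satisfies
\[
 Q_P+Y_P+R_P>\delta_P .
\]
\end{proposition}

\begin{proof}
Let $\beta$ be the sum of the $\beta_g$ over the gaps under $P$. If $\beta\le3$,
there are at most three holes under $P$. If $\beta>0$, choose a gap under $P$ which
minimizes $d_P(g)/D(g)$, and abbreviate this fraction to $d/D$. By \eqref{eq:Q},
\begin{equation}\label{eq:gap}
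 R_P\ge\beta d/D,\qquad Q_P+R_P\ge\psi_\beta(d,D).
\end{equation}
Only exceptional blocks can have $Y_P<0$, so we may assume that $(k,\ell)$ occurs
in \eqref{eq:table}.

\emph{Case 1: $\ell\ge2$ and $\beta\le3$.}
In Lemma~\ref{lem:long} we have $N\ge w-(k-1)\ell-3$. Let $k=2$. Either all
$\nu_P(I)$ vanish and $N\ge8-\ell$, or $w\ge17$ and $N\ge14-\ell$. In both cases
$Q_P+Y_P\ge\ell(8-\ell)/2\ge6$. For the types $(3,2)$, $(3,3)$ and $(4,2)$ we have
$N\ge10$, so $Q_P+Y_P\ge4\ell\ge8$. This suffices, since $\delta_P\le5$.

\emph{Case 2: $\ell\ge2$ and $\beta\ge4$.}
Here $d\ge\ell\ge2$, so $Q_P+R_P\ge11/3$. This suffices unless $P$ is rigid or of
type $(3,2)$. If $P$ is rigid, Lemma~\ref{lem:long} and \eqref{eq:psi} give a total
of at least $11/3+1>4$ for $\ell=2$, and at least $4+2>5$ for $\ell\ge3$.
Let $P$ have type $(3,2)$, so that $\delta_P=4$ and all $\nu_P(I)$ vanish. If
$\beta\ge7$, the total is at least $11/2$. Otherwise one of the two intervals between
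consecutive bands has at most three holes. It contains $w/2-2\ge9$ integers, so
$Q_P+Y_P\ge N\ge6$.

\emph{Case 3: $\ell=1$.}
Put $T=Q_P+Y_P+R_P+\eta_P$. Then $T\ge Q_P+R_P$ by Lemma~\ref{lem:short}(i). Let
$\theta=\min(\frac12,d/D)$, with $\theta=\frac12$ if $\beta=0$. An isolated point
which is not bad is followed by a gap with $d_P(g)=D(g)=1$. That gap contributes
$\beta_g\ge\theta\beta_g+\frac12$ to $R_P$, and distinct points give distinct gaps.
Hence Lemma~\ref{lem:short}(i) gives
\begin{equation}\label{eq:T}
 T\ge\theta\beta+N^*/2,
\end{equation}
where $N^*$ counts the points of $\Omega\setminus B_P^*$ under $P$ which are not bad.

Suppose that $k=2$ and $P$ is not exceptional. We need $T>2$. If $\beta\ge4$, then
$T\ge7/3$. Otherwise ten consecutive integers under $P$ contain at most three holes
and at most one bad point, so $T\ge3$.

In the remaining cases Lemma~\ref{lem:short}(iii) applies, and it suffices to prove
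$T>3$. If a gap with $\beta_g=4$ has points on both sides of $c$, then $P$ is not
exceptional and $k$ is even. Thus $d_P(g)\ge2$, and
$T\ge\psi_4(d_P(g),D(g))\ge11/3$. If $\beta\ge7$, then $T\ge13/4$. We may therefore
assume that
\[
 \min(h,4)+\min(h',4)\le\beta\le6,
\]
where $h\le h'$ are the numbers of holes under $P$ on the two sides of $c$.
If $h'\le3$, then $N^*\ge12-h-h'$, and \eqref{eq:T} gives
\[
 T\ge6-\tfrac12(h+h')+\theta(h+h')>3 .
\]
If $h'\ge4$, then $h\le2$, $\beta\ge4+h$ and $N^*\ge6-h$. For $\theta>1/6$ we obtain
\[
 T>\tfrac16(4+h)+\tfrac12(6-h)\ge3 .
\]
For $\theta\le1/6$ we have $D\ge6d$, and \eqref{eq:gap} gives
$T\ge\psi_4(d,D)\ge19/6$.
\end{proof}

\begin{proposition}\label{prop:second}
Every block satisfies
\[
 Q_P+Y_P+\sum_I\frac{|I|\,d_P(I)}{2D(I)}+\sum_g\frac{3d_P(g)}{2D(g)}
 >\delta_P-\frac{k\ell}2 .
\]
\end{proposition}

\begin{proof}
If there is no gap under $P$, this follows from Proposition~\ref{prop:first}.
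Assume that there is one. By Lemmas~\ref{lem:long} and~\ref{lem:short}(i), the sum
of the second and third terms is nonnegative. By \eqref{eq:Q} and \eqref{eq:psi},
the left side is at least $5/4$. By \eqref{eq:table}, the right side is at most $1$,
with two exceptions.

For a rigid block with $\ell=2$ or $3$, the right side is $2$. Here
Lemma~\ref{lem:long} raises the left side to at least $3/2+1$.

For a block of type $(3,1)$, the right side is $3/2$. If two gaps lie under $P$,
the left side is at least $\psi_3(1,D)\ge2$, where $D$ is the larger value of
$D(g)$. Otherwise one side of $c$ has no holes under $P$. All isolated points on that
side are bad, so Lemma~\ref{lem:short}(i) and (iii) give $Q_P+Y_P\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call a connected component of the union of the real intervals
$[\min B_P,\max B_P]$ a \emph{cluster}. Let $\gamma$ be the number of clusters. There
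are $s=s(\lambda)$ gaps; let $s_0$ count those with $D(g)=0$. A character interval
with $D(I)=0$ either ends at $\max\Omega$, or is followed immediately by a cluster or
by a gap with $D(g)=0$. Hence
\begin{equation}\label{eq:u}
 u\le\gamma+s_0+1 .
\end{equation}

Sum $Q_P+Y_P+R_P-\delta_P$ over the blocks in one cluster. The result is an integer,
because $\sum_Pd_P/D=1$ at each hole or character in the cluster and $p(P,P')=0$ for
blocks in different clusters. By Proposition~\ref{prop:first}, it is at least $1$.
Lemma~\ref{lem:degree} now gives
\begin{equation}\label{eq:final}
 j-2n+\sum_{D(g)>0}\beta_g\ge\gamma-u\ge-s_0-1 .
\end{equation}
Since every $\beta_g$ is at least $1$, we obtain $j\ge2n-1-\sum_t\min(a_t,4)$.

Likewise, twice the difference of the two sides in Proposition~\ref{prop:second} sums
to a positive integer over each cluster. At most $n-u$ points of $\Omega$ lie in
clusters, so
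\[
 2\sum_P(Q_P+Y_P-\delta_P)+(n-u)+3(s-s_0)\ge\gamma .
\]
By Lemma~\ref{lem:degree} and \eqref{eq:u}, we obtain
$2j-3n\ge\gamma-u-3(s-s_0)\ge-1-3s$.

Both bounds pass from the modules $\cA_\fc[G,C]$ to $\cA_\fc$. By \eqref{eq:franke},
a nonzero class of codimension $i$ requires $n+i\ge j(\cA_\fc)$ for some $\fc$. Thus
$i\ge n-1-\sum_t\min(a_t,4)$ and $2i\ge n-1-3s$.
\end{proof}

\section{Residues for repeated factors of rank two}\label{sec:residue}

\begin{theorem}\label{thm:rank-two}
Let $U$ be a segment of type $(2,\ell)$ with $2\le\ell\le5$, and let $G$ be a proper
subset of its links. Then $j(\cA_U[G,\varnothing])\ge b(2,\ell)+3$.
\end{theorem}

The principle that the highest class of a residual representation dies in automorphic
cohomology is due to Rohlfs and Speh \cite{RS}; see also Mundy \cite{Mundy}. We need
the class to die in a specified submodule, so we give a direct argument. Put
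$b=b(2,\ell)$, and let $\Sigma_U$ be the product of the elements of $U$ in decreasing
order.

\begin{lemma}\label{lem:onto}
The Langlands quotient map induces a surjection
$\cH^{b+1}_\varepsilon(\widetilde\Sigma_U)\to\cH^{b+1}_\varepsilon(\widetilde J_U)$.
\end{lemma}

\begin{proof}
Since $\ell-1<w/2$, the span of $U$ lies strictly between its bands $L_1$ and $L_2$.
Consider the finitely many real standard modules $\Sigma$ with parameter $B_U$ whose
Langlands exponents all lie in this span. They include $\Sigma_U$. The exponent of
$\sigma(x,y)$ is $(x+y)/2$. So each $\Sigma$ is a product of $\ell$ factors
$\sigma(x,y)$ with $x\in L_1$ and $y\in L_2$. Each factor has $j=1$, and each pair of
factors contributes at least $1$ to $\kappa$. By Lemma~\ref{lem:induction},
$j(\Sigma)\ge\ell+\binom\ell2=b$.

Let $K$ be the kernel of the map from $\Sigma$ to its Langlands quotient. The
constituents of $K$ have strictly smaller exponent vectors in the dominance order
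\cite[IV.4.13]{BW}. Their largest exponent is thus no larger, and their smallest
exponent is no smaller. So they are Langlands quotients of modules in the same family.
By induction on the dominance order and \eqref{eq:les}, we obtain $j(K)\ge b$ and
$j(\Sigma/K)\ge b$. Hence $\cH^b_\varepsilon(\widetilde K)=0$, and \eqref{eq:les} gives
the surjection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank-two}]
Suppose first that $G$ omits only one link $e$. Let $\Delta$ and $\Delta'$ be the parts
of $U$ above and below $e$. Put $X=\cA_U[G,\varnothing]$ and
$\cI=\widetilde J_\Delta\times\widetilde J_{\Delta'}$. By \eqref{eq:cut} and
\eqref{eq:vertex}, there is an exact sequence
\begin{equation}\label{eq:X}
 0\to\widetilde J_U\to X\to\cI\to0 .
\end{equation}
By Proposition~\ref{prop:known}(ii), the only nonzero group
$\cH^j_\varepsilon(\widetilde J_U)$ with $j\le b+2$ is a line at $j=b+1$. By
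Lemma~\ref{lem:induction} and \eqref{eq:additive}, the only nonzero group
$\cH^j_\varepsilon(\cI)$ with $j\le b+2$ is a line at $j=b+2$. We must show that the
connecting map between these lines is nonzero. Equivalently,
$\cH^{b+1}_\varepsilon(\widetilde J_U)\to\cH^{b+1}_\varepsilon(X)$ must be zero.

Let $E(f,z,z')$ be the Eisenstein series induced from
$J_\Delta|\det|^z\times J_{\Delta'}|\det|^{z'}$. It is the iterated residue, along the
links in $G$, of the cuspidal Eisenstein series of $U$. The latter series becomes
holomorphic after multiplication by one linear form for each link, and its full residue
is $J_U$; see \cite[II.2--II.3]{MW89} and \cite[Proposition~4.5]{Deng}. Thus
$(z-z')E(f,z,z')$ is holomorphic at the origin. On $z=z'$ it is a twist of a surjection
$J_\Delta\times J_{\Delta'}\to J_U$.

Taking derivatives of this holomorphic family defines a module map $\Xi:\cI\to\cA_U$.
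Its image lies in $X$, by the proof of Lemma~\ref{lem:eisenstein}(ii). The derivatives
along $z=z'$ form the submodule $(J_\Delta\times J_{\Delta'})\otimes\C[\log|\det|]$ of
$\cI$. This submodule is a quotient of $\widetilde\Sigma_U$, and $\Xi$ restricts to the
residue map on it. Consequently the composite
$\widetilde\Sigma_U\to\widetilde J_U\to X$ factors through $\cI$. Since
$\cH^{b+1}_\varepsilon(\cI)=0$, Lemma~\ref{lem:onto} gives the required vanishing.

In general, choose a link $e\notin G$, and apply \eqref{eq:cut} to all the other links
outside $G$. By Proposition~\ref{prop:structure}, each graded piece is a product of
modules $\widetilde J_\Delta$ and one module of the kind just treated.
Lemma~\ref{lem:induction}, Proposition~\ref{prop:known}(i) and \eqref{eq:additive} give
the bound.
\end{proof}

\section{Cohomology at the boundary of the range}\label{sec:sharp}

\subsection{Construction of classes}
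We concatenate the following \emph{units}. Each has a weight set, defined up to
translation, of some size $m$. Its \emph{codimension} is an integer $i$ for which it
supplies a class in $\cH^{m+i}_\varepsilon$.

\emph{The units $\sA_r$, for $r=1,2,3$.}
Take $r$ cuspidal representations of rank two with the same $w$ and consecutive
centres, such that neighbouring ones come from different eigenforms. This is possible
for every odd $w\ge27$, since there are then at least two eigenforms of weight $w+1$.
There are no links, so $\cA_\fc=\cI_\varnothing$. By Lemma~\ref{lem:induction}, there is
a class at $j=2r+\binom r2$ for both $\varepsilon$. The size is $2r$, the codimension is
$\binom r2$, and there is one gap, of length $w-r$.

\emph{The unit $\sS$.}
There is a nonzero Siegel cusp form of degree two, level one and weight
$\Sym^{36}\otimes\det^3$ \cite[Section~2.1]{Petersen}. A level-one eigenform of weight
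$\Sym^d\otimes\det^3$ with $d>0$ transfers to a level-one cuspidal representation of
$\PGL_4$ with weights $\{0,1,d+2,d+3\}$, up to translation; see \cite[Chapter~4]{CR} and
\cite[Section~9.1]{CL}. Proposition~\ref{prop:known}(i) gives a class at $j=5$ for both
$\varepsilon$. The size is $4$, the codimension is $1$, and the gap has length $36$.

\emph{The unit $\mathsf O$.} This is a gap of length $2$, with no weights.

\emph{The units $\sI_m$.}
The weight set is an interval of length $m$, and the codimension is $m-1$. By
Brown--Chan--Galatius--Payne \cite[Section~1.4]{BCGP},
$H_{m-1}(\GL_m(\Z);\St_m)\ne0$ if $m-1$ is a sum, possibly empty, of odd integers at
least $3$. The dualizing module of $\GL_m(\Z)$ is $\St_m\otimes\det^{m-1}$ \cite{PS}.
Together with $H^0(\GL_2(\Z);\C)\ne0$, this shows that
\begin{equation}\label{eq:interval}
 H^{N_m-m+1}(\GL_m(\Z);{\det}^{m-1+h})\ne0\quad\text{if}\quad
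 \begin{cases}h\text{ is even and }m\notin\{2,3,5\},\text{ or}\\
 h\text{ is odd and }m=2.\end{cases}
\end{equation}

Consider a word in these units in which letters $\sI_m$ alternate with the other
letters, and which neither begins nor ends with $\mathsf O$. Place its units next to
each other in $\Z$, from right to left. This gives a set $\Omega=\Omega_\lambda$, and
$s(\lambda)$ is the number of letters other than the $\sI_m$.

\begin{lemma}\label{lem:word}
Suppose that each letter $\sI_m$ satisfies the condition in \eqref{eq:interval}, where
$h$ is the number of holes above it. Then $H^{N_n-i}(\Gamma_n;V_\lambda)\ne0$, where $i$
is the sum of the codimensions of the units.
\end{lemma}

\begin{proof}
Take $\varepsilon\equiv\max\Omega+1$. Let a letter $\sI_m$ occupy
$\Omega'=\{x,\dots,x+m-1\}$, with $o$ weights and $h$ holes above it. Then
$\max\Omega=x+m-1+o+h$. So $F_{\Omega',\varepsilon+o}$ restricts to
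$\det^{1-x+\varepsilon+o}=\det^{m-1+h}$ on $\GL_m(\Z)$. By \eqref{eq:franke} and
\eqref{eq:interval}, we can choose a support with parameter $\Omega'$ whose group
$\cH^{2m-1}_{\varepsilon+o}$ is nonzero.

Let $\fc$ be the union of the supports of all the units. No link joins two units.
Indeed, linked characters have consecutive weights, and linked elements of higher rank
have interlacing weights. For each $S$ we may take $\bD(S)=\bD'(S)$ in
Lemma~\ref{lem:compare}. Hence $\cA_\fc$ is the product of the modules of the units. Now
apply Lemma~\ref{lem:induction}, with $\kappa=0$, and \eqref{eq:franke}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(i) Only $\sA_2$ has a gap of odd length. So Lemma~\ref{lem:word} applies to the
following words, each of which has $s$ gaps.
\[
\begin{array}{l|l|l}
 n&\text{word}&\text{codimension}\\\hline
 s+1+2r\quad(0\le r\le s)&\sI_1(\mathsf O\,\sI_1)^{s-r}(\sA_1\sI_1)^r&0\\
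 3s+1+2r\quad(1\le r\le s)&\sI_1(\sA_1\sI_1)^{s-r}(\sS\,\sI_1)^r&r\\
 5s+2&\sI_1(\sS\,\sI_1)^{s-1}\sA_2\sI_2&s+1\\
 5s+3&\sI_1(\sS\,\sI_1)^{s-1}\sA_3\sI_1&s+2\\
 5s+5&\sI_4(\sS\,\sI_1)^{s-1}\sA_2\sI_2&s+4\\
 5s+m\quad(m=4\text{ or }m\ge6)&\sI_m(\sS\,\sI_1)^s&s+m-1
\end{array}
\]
In the first two rows with $r\ge1$, we may also delete the last letter. This lowers $n$
by one and preserves $s$ and the codimension. Every $n\ge s+1$ now occurs, and in each
case the codimension is $\mu(n,s)$.

(ii) Put $s=s(\lambda)$. Across a gap of length $a_t$, place a unit $\sA_3$ with
$w=a_t+3\ge27$. Then $\Omega_\lambda$ is the weight set of a word
$\sI_{m_0}\sA_3\sI_{m_1}\cdots\sA_3\sI_{m_s}$ in which every $m_t$ is at least $6$ and
$\sum_tm_t=n-6s$. Lemma~\ref{lem:word} gives a class of codimension
\[
 (n-6s)-(s+1)+3s=n-1-4s .
\]
Theorem~\ref{thm:main} excludes all smaller codimensions.
\end{proof}

\subsection{An example: symmetric powers}
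A gap at the end of $\Omega$ costs less than a gap in the middle, and the same count
detects this.

\begin{proposition}
For all $a\ge1$ and $i<n-3$, we have $H^{N_n-i}(\Gamma_n;\Sym^a\C^n)=0$. The group with
$i=n-3$ is nonzero if $n\ge8$ and there is a nonzero cusp form of level one and weight
$a+2$.
\end{proposition}

\begin{proof}
Here $\Omega=\{1-a,2,3,\dots,n\}$ has one gap $g$. In the notation of
Section~\ref{sec:bound}, we must show that $j\ge2n-3$. If $D(g)=0$, this follows from
\eqref{eq:final}.

Otherwise $1-a$ is a weight of a block $P$ with $\ell=1$, and $d_P(g)=D(g)=1$. Use the
allowance $\beta_g=3$. This changes only $R_P$, which becomes $3$. The inequality of
Proposition~\ref{prop:first} is then clear if $k\ge8$, or if $k=2$ and $P$ is not
exceptional. In the other cases $B_P^*$ has a second element which is at most $c$, so
there is no hole above $c$. Lemma~\ref{lem:short} gives $Q_P+Y_P+\eta_P\ge3$, and the
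inequality holds again. No character interval precedes the first cluster, so
$u\le\gamma$. The first inequality in \eqref{eq:final} now gives $j-2n+3\ge0$.

For the last assertion, use the cusp form to define a unit $\sA_1$ with $w=a+1$, and
apply Lemma~\ref{lem:word} to the word $\sI_{n-2}\sA_1$.
\end{proof}

\end{document}
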